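\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\title{Polynomial-Time Density Estimation of Gaussian Mixtures with Sharp Sample Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A density estimator is developed for mixtures of any fixed number $k$ of Gaussians on $\R^d$ with unknown means and unknown, unequal covariances. With unrestricted computation, about $d^2/\eps^2$ observations give total variation error $\eps$. The known polynomial-time guarantees require $d^{O(k)}$ times a large power of $1/\eps$. We prove that $d^k/\eps^2$ observations suffice in polynomial time, up to logarithmic factors, and that $d^2/\eps^2$ suffice for every $k$ if the components have zero mean. The first bound matches the low-degree lower bound, and the second matches the minimax lower bound. The mixing weights are bounded below, but no separation or conditioning is assumed. The main device is dimension reduction by the leading eigenvectors of squared covariance differences, which is carried out here without group labels.

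\noindent{\bf Key words}: Covariance difference; Density estimation; Dimension reduction; Gaussian mixture; Statistical-computational gap.
\end{abstract}

\section{Introduction}
\subsection{Motivation from unlabelled groups}
Populations often differ mainly in how they fluctuate. For labelled signals with a common mean, Jiao, Frostig and Ombao (2020) locate the discrepancy in the leading eigenfunctions of $(C_0-C_1)^2$, where $C_0$ and $C_1$ are the group covariance operators. Without labels, Gaussian groups form a mixture. Ashtiani et al.\ (2020) showed that such a mixture can be estimated from about $kd^2/\eps^2$ observations in exponential time. The number of observations needed in polynomial time has remained open. This paper has two goals:
\begin{itemize}
\item[(1)] To find the exponents of $d$ and $1/\eps$ that are attainable in polynomial time for every fixed $k$.
\item[(2)] To decide whether polynomial time has any cost in these exponents when the groups differ only in covariance.
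\end{itemize}

\subsection{Our contributions and existing work}
We attain sample size $d^k/\eps^2$ for general means and $d^2/\eps^2$ for zero means. Both bounds hold up to a factor polynomial in $\log(d/\eps)$ and in the inverse of the smallest weight.

Kalai et al.\ (2010), Moitra and Valiant (2010) and Belkin and Sinha (2010) gave the first polynomial-time estimators without separation, with very large exponents. Hardt and Price (2015) obtained about $d^{30}\eps^{-36}$ for two components with weights bounded below. Bakshi et al.\ (2022) obtained $d^{O(k)}\eps^{-O_k(1)}$, also allowing outliers and arbitrary weights. To our knowledge, this is the best previous general bound. Anderson et al.\ (2024) cluster zero-mean mixtures with $d^{O(1)}$ observations, but require separation. Diakonikolas et al.\ (2017) proved a $d^{\Omega(k)}$ statistical query lower bound. Sharp polynomial-time rates are known in one dimension (Acharya et al., 2017; Compton and Li, 2026) and for identity covariances (He and Cheng, 2026).

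Several tools are adapted from earlier work. Squared covariance differences also occur in Cook and Weisberg (1991). Recovering covariances up to low-rank terms follows Bakshi et al., whose algorithm we run on synthetic data. Anderson et al.\ use the positivity of the fourth cumulant. Making polynomials spectrally flat follows De and Servedio (2014), and growing a subspace by tensor unfoldings is used by Damian et al.\ (2025). Counting sign changes along the heat flow follows Kalai et al. Recovering polynomial multiples of Gaussians from their moments through differential operators follows Liu and Moitra (2022). The pilot estimator draws on spectral splitting (Vempala and Wang, 2004), Gaussian rejection sampling (Diakonikolas et al., 2018) and recursive preconditioning (Kamath et al., 2019).

The estimator improves on the existing guarantees in three ways: 1.) The exponent of $1/\eps$ is $2$ for every $k$. 2.) The exponent of $d$ matches the lower bounds in Section 3. 3.) Zero-mean components need not be separated.

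Section 2 gives the procedure and its guarantees, Section 3 the lower bounds, and Section 4 the limitations. The remaining proofs form the supplementary material at the end.

\section{Model, algorithm, and rates}
\subsection{General setting and preliminaries}
Fix $k\ge2$. Write $\gamma_{\mu,\Sigma}$ for the density of $N(\mu,\Sigma)$, and put $\gamma=\gamma_{0,I}$. The observations are i.i.d.\ from $p=\sum_{i\le k}w_i\gamma_{\mu_i,\Sigma_i}$, with $\Sigma_i\succ0$. Set
\[
m=k\ \text{ in general},\qquad m=2\ \text{ if all }\mu_i\text{ are known to be zero}.
\]
Time is counted in real arithmetic, with eigendecomposition, elementary functions and random sampling as primitives.

Homogeneous polynomials are identified with symmetric tensors. The norm $\|\cdot\|$ is the Hilbert--Schmidt norm, with different degrees orthogonal. A vector $u$ also denotes the form $\langle u,t\rangle$, and $[M](t)=t^\top Mt$. For a subspace $V$ with projection $\Pi_V$, let $M^V=\Pi_{V^\perp}M\Pi_{V^\perp}$ and $P^V=P\circ\Pi_{V^\perp}$. For a signed density $g$, define
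\[
\F g(t)=\int e^{\langle t,x\rangle-|t|^2/2}g(x)\,dx,\qquad\text{so that}\qquad \F p=\sum_iw_ie^{\mu_i+[\Sigma_i-I]/2}.
\]
Its Taylor polynomial $\F_Jg$ of degree $J$ collects the Hermite moments of $g$. Call $N(\mu,\Sigma)$ \emph{$\ell$-bounded} if $|\mu|\le\ell$ and $\|\Sigma-I\|\le\ell$.

\subsection{Discriminative features without labels}
For centered data, put $A_i=\Sigma_i-\mathrm{Cov}(X)$. The fourth cumulant is proportional to
\begin{equation}\label{cum}
\sum_iw_i\big([A_i+\mu_i\mu_i^\top]^2-\tfrac23\mu_i^4\big).
\end{equation}
View it as an operator on symmetric matrices. Its leading eigenmatrix $N$ takes the place of the unavailable difference $C_0-C_1$. The \emph{leading features} of a positive semidefinite matrix are its eigenvectors with eigenvalue at least a small constant $c_0$. Either $N$ or the leading features of $N^2$ explain a fixed share of the remaining discrepancy, so we record both and repeat.

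We then remove features of the squared differences until what remains is flat. Symmetric matrices $W_1,\dots,W_q$ form a \emph{$\phi$-flat system} if they are orthonormal and $\|W_a\|_\op\le\phi$. The forms $[W_a]$ of a flat system behave like independent variables. This reduces the estimation of moments of any fixed order to tensors of order at most $2m$.

\subsection{Estimation procedure}
\textbf{Algorithm 1.} Each step uses fresh observations. Unknown discrete choices are enumerated, which gives polynomially many branches.

\textbf{Step 1.} Whiten the data, and split the components into groups whenever they can be separated almost perfectly.

\textbf{Step 2.} Localize around each component by Gaussian rejection sampling. Estimate the localized moments with the features above, and obtain a pilot Gaussian from them.

\textbf{Step 3.} Fit a sum of polynomial multiples of the pilots to the localized moments by least squares.

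\textbf{Step 4.} Choose a branch by minimum distance.

\subsection{Rates}
The first result concerns moments. Its exponent of $d$ does not depend on their order.

\begin{theorem}\label{t1}
Fix $k$ and $J$. There is a constant $C$ with the following property. Let $0<\eta<1/2$ and $\ell\ge C\log(d/\eta)$. Suppose that all components are $\ell$-bounded, with arbitrary weights. From $d^m\eta^{-2}\ell^C$ observations, in time polynomial in this number, $\F_Jp$ can be estimated within $\eta$ with probability at least $1-e^{-\ell}$.
\end{theorem}

The main result needs no bounds on the means or covariances.

\begin{theorem}\label{t2}
Fix $k$. Let $0<\eps<1/2$, and suppose $w_i\ge w$ for all $i$. Given $\eps$, $w$ and
\[
n=C\,\frac{d^m}{\eps^2}\Big(\frac{\log(d/\eps)}{w}\Big)^{C'}
\]
observations, Algorithm 1 runs in time $n^{O(1)}$ and returns an explicit function $h\ge0$ with $\|h-p\|_{L^1}\le\eps$ with probability at least $0.9$. The density $h/\int h$ can be sampled in expected polynomial time. The constants depend only on $k$.
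\end{theorem}

\section{Comparison with lower bounds}
A single zero-mean Gaussian already requires order $d^2/\eps^2$ observations (Devroye et al., 2020). For fixed $k$ and $w$, the zero-mean bound is therefore minimax optimal up to logarithms.

For general means, we recall the standard low-degree calculation for the construction of Diakonikolas et al.\ (2017), keeping track of $\eps$. Let $\xi$ follow the $k$-point Gauss--Hermite rule, whose weights depend only on $k$. Let $p_v$ have law $\delta\xi+N(0,1-\delta^2)$ along a unit vector $v$, and be independently standard normal on $v^\perp$.

The Hermite moments of $\xi$ vanish in orders $1,\dots,2k-1$, but not in order $2k$. For small $\delta$, characteristic functions therefore give $\|p_v-\gamma\|_{L^1}\ge c\delta^{2k}$. Choose $\delta$ so that this bound equals $3\eps$. An $\eps$-accurate estimator then distinguishes $p_v$ from $\gamma$.

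By Cram\'er's inequality, the normalized Hermite coefficients of $p_v$ along $v$ satisfy $\lambda_j^2\le C\delta^{2j}$. Let $v,v'$ be independent and uniform, and put $r=\langle v,v'\rangle$. Project the likelihood ratio of $n$ observations, averaged over $v$, onto degrees at most $D\le d$. The squared norm of the projection is the expectation of $(1+\sum_{j\ge2k}\lambda_j^2r^j)^n$ truncated at $r^D$. Since $Er^j\le(D/d)^{j/2}$ for $j\le D$, it is at most
\[
\exp\{Cn\eps^2(D/d)^k\}.
\]
Thus polynomial tests of degree $D$ fail when $n=o(d^k\eps^{-2}D^{-k})$. For polylogarithmic $D$, both exponents agree with Theorem \ref{t2}.

\section{Conclusion}
Eigenvectors of squared covariance differences remain effective when labels are absent. For zero-mean mixtures they close the statistical-computational gap up to logarithms. For general mixtures they reach the low-degree threshold. That threshold is a lower bound for a restricted class of methods, and we do not prove it for all polynomial-time algorithms. Our output is not itself a $k$-component mixture, the exponent of the running time depends on $k$, and the dependence on $w$ in Theorem \ref{t2} is not optimized.

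\appendix
\section*{Supplementary material}
Polynomial degrees are bounded by constants unless a series is being discussed. We write $a\lesssim b$ or $a=\tO(b)$ for a bound $\ell^Cb$, and take $\ell$ large enough to absorb constants. We use $\|PP'\|,\|P(\partial)P'\|\le C\|P\|\|P'\|$ and two standard Gaussian bounds.
\begin{itemize}
\item[(G1)] For every $j$, the degree-$j$ Hermite term of $\gamma_{\mu,I+A}/\gamma$ has $L^2(\gamma)$ norm at most $C^j(|\mu|+\|A\|^{1/2})^j$. Indeed, this norm is $\sqrt{j!}$ times the norm of the degree-$j$ term of $e^{\mu+[A]/2}$.
\item[(G2)] Let $H_x$ be the degree-$J$ Taylor polynomial of $e^{\langle t,x\rangle-|t|^2/2}$. For an $\ell$-bounded Gaussian $X$, we have $E\langle H_X,P\rangle^2\le\ell^C\|P\|^2$. To see this, write $X=\mu+\Sigma^{1/2}Z$. Then $H_X(t)$ is the truncation of $e^{\mu+[\Sigma-I]/2}H_Z(\Sigma^{1/2}t)$, and Hermite orthogonality applies to $H_Z$.
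\end{itemize}

\section{Four lemmas}
\begin{lemma}\label{noise}
In the setting of Theorem \ref{t1}, let $B$ be a fixed bilinear map from $\R^a\times\R^b$ to polynomials, with $\|B(u,v)\|\lesssim|u||v|$ and $a,b\lesssim d^m$. Average $H_X$ over $\lceil(a+b)/\eta^2\rceil$ observations. Then the matrix $\langle\overline H-\F_Jp,B(\cdot,\cdot)\rangle$ has operator norm $\tO(\eta)$, with failure probability at most $e^{-2\ell}$.
\end{lemma}
\begin{proof}
By (G2), both matrix variances of a summand are $\tO(a+b)$. By hypercontractivity, its entries are $\tO(1)$, and its norm is $\tO(a+b)$, outside an event of probability $e^{-\ell^2}$. Truncation on this event has negligible bias by Cauchy--Schwarz. Apply the matrix Bernstein inequality (Tropp, 2012).
\end{proof}

For a $\phi$-flat system with $q=O(\ell)$, put $\partial_a=\frac12[W_a](\partial)$ and $[W]^\alpha=\prod_a[W_a]^{\alpha_a}$. Define
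\[
\mathcal E_\alpha=\sum_\beta\frac{(-1)^{|\beta|}}{\alpha!\beta!}[W]^\beta\partial^{\alpha+\beta}.
\]

\begin{lemma}\label{extract}
Let $S=\sum_\alpha[W]^\alpha P_\alpha$, where $\|\partial_aP_\alpha\|\lesssim\phi\|P_\alpha\|$ for all $a,\alpha$. Then $\|\mathcal E_\alpha S-P_\alpha\|\lesssim\phi\max_\beta\|P_\beta\|$. In particular, $\max_\alpha\|P_\alpha\|\lesssim\|S\|$ if $\phi\le\ell^{-C}$.
\end{lemma}
\begin{proof}
The product rule gives
\[
\partial_a([W_b]P)=\mathbf 1_{a=b}P+[W_b]\partial_aP+2t^\top W_bW_a\nabla P.
\]
The last term has norm $O(\phi\|P\|)$. Thus, up to the stated error, each $\partial^\beta$ acts on $S$ as formal differentiation in the symbols $[W_a]$. For formal differentiation, $\mathcal E_\alpha S=P_\alpha$ is Taylor's formula. The last claim follows because $\mathcal E_\alpha$ has norm $\tO(1)$.
\end{proof}

The next lemma counts the rounds in which a known subspace $Z$ grows towards an unknown subspace $U$ of bounded dimension. Start with $U_*=U$. Before each round, while $U_*$ contains a unit vector within $\eta$ of $Z$, replace $U_*$ by the orthogonal complement of that vector in $U_*$. Put $Z^+=Z+U_*$. A round is a \emph{hit} if some unit vector of $Z^+\ominus Z$ has projection of length at least $c$ on the enlarged $Z$.

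\begin{lemma}\label{hits}
Every unit vector of $U$ is within $C\eta$ of $Z^+$. The space $U_*$ changes $O(1)$ times, and there are $O(\log(1/\eta))$ hits.
\end{lemma}
\begin{proof}
The first two claims follow from the construction. Before each round, the product of the singular values of $\Pi_{Z^\perp}$ on $U_*$ lies in $[\eta^{\dim U},1]$. While $U_*$ is unchanged, this product never increases, and a hit multiplies it by at most $\sqrt{1-c^2}$.
\end{proof}

Suppose $B\succeq0$ has bounded trace, and $u^\top Bu\ge2c_0$ for a unit $u\in Z^+\ominus Z$. Then $B$ has $O(1)$ leading features, and adding them to $Z$ is a hit.

The last lemma determines the exponent $k$. Its qualitative form concerns the polynomial system of Ho and Nguyen (2016) and is not claimed as new. We need a bound that is uniform in the weights.

\begin{lemma}\label{oned}
Let $w_i\ge0$ and $r_i=|\mu_i|+|a_i|^{1/2}\le1$, with $\mu_i,a_i\in\R$. Write $\sum_{i\le k}w_ie^{\mu_is+a_is^2/2}=\sum_jf_js^j$. Then
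\[
\Theta:=\sum_iw_ir_i^{2k}\le C_k\max_{1\le j\le2k}|f_j|.
\]
\end{lemma}
\begin{proof}
Use induction on $k$. Suppose the maximum is $o(\Theta)$ along a sequence. Rescaling $s$ so that $\max_i r_i=1$ preserves this property. Pass to a subsequence on which every $(\mu_i,a_i)$ converges. Let $I_0$ index the zero limits, and put $h=|I_0|<k$ and $\omega=\sum_{i\notin I_0}w_i$.

By induction, $\sum_{I_0}w_ir_i^{2h}=O(\omega)+o(\Theta)$; this is trivial if $h=0$. Hence $\sum_{I_0}w_ir_i^j=o(\omega+\Theta)$ for $j>2h$, and so $\Theta=O(\omega)$. Divide by $\omega$ and take a further limit. This gives a convex combination
\[
g(s)=\sum_{i\notin I_0}w_i'e^{\mu_is+a_is^2/2},\qquad(\mu_i,a_i)\ne0,
\]
whose coefficients $g_j$ vanish for $2h<j\le2k$. Rescale so that $|a_i|<1$, and put
\[
\psi=\sum_{i\notin I_0}w_i'\gamma_{\mu_i,1+a_i}-\sum_{j\le2h}g_j(-1)^j\gamma^{(j)}.
\]
Since $g$ is not a polynomial, $\psi\ne0$. Since $\psi$ is orthogonal to all polynomials of degree at most $2k$, it changes sign at least $2k+1$ times.

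Now produce $\psi$ by the heat flow, inserting its sources in order of decreasing variance. Gaussian convolution does not increase the number of sign changes of a signed measure (Karlin, 1968), and a positive atom adds at most two. Approximate the source of the second sum by $2h+1$ signed atoms in a shrinking interval, and delete any earlier mass in that interval.

If this source comes first, it has at most $2h$ sign changes and at most $k-h$ atoms follow. Otherwise all earlier mass is positive, so there are at most $2h+2$ sign changes and at most $k-h-1$ atoms follow. Both cases give at most $2k$ sign changes. This bound survives the pointwise limit, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t1}}
It suffices to obtain error $\tO(\eta)$ when $\eta\le\ell^{-C}$, and then rescale $\eta$. We may assume $J\ge4m$.

Estimate the mean and covariance within $\tO(\eta)$ by $\hat\mu$ and $\widehat\Sigma$, taking $\hat\mu=0$ in the zero-mean case. Multiply $\F_Jp$ by $e^{-\hat\mu-[\widehat\Sigma-I]/2}$ and truncate at degree $J$. This operation and its inverse have norm $\tO(1)$. Rename $\mu_i-\hat\mu$ as $\mu_i$, and put $A_i=\Sigma_i-\widehat\Sigma$. We must estimate the truncation $F$ of $\sum_iw_ie^{\mu_i+[A_i]/2}$, where
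\begin{equation}\label{center}
\sum_iw_i\mu_i=\tO(\eta),\qquad\sum_iw_i(A_i+\mu_i\mu_i^\top)=\tO(\eta).
\end{equation}
Each occurrence of $\widehat F$ denotes an empirical version from a fresh batch. Take $\phi=\ell^{-C_1}$ with $C_1$ large. The exponents hidden in the error bounds of the next two lemmas do not depend on $C_1$.

\begin{lemma}[Covariance differences]\label{diff}
One can compute a subspace $V$ of dimension $\tO(\phi^{-2})$ and a $\phi$-flat system on $V^\perp$, with span $\mathcal W$ of dimension $O(\ell)$, such that
\[
A_i^V=D_i+L_i+R_i,\quad D_i\in\mathcal W,\quad \operatorname{rank}L_i\le2k+1,\quad\sum_iw_i\|R_i\|^2\lesssim\eta.
\]
All three summands have norm $\tO(1)$.
\end{lemma}
\begin{proof}
For a quartic $K$, let $\|K\|_\op=\sup\langle K,[M][M']\rangle$ over symmetric $M,M'$ of norm one. We use the identity
\begin{equation}\label{pair}
\langle[R]^2,[M][M']\rangle=\tfrac13\langle R,M\rangle\langle R,M'\rangle+\tfrac23\operatorname{tr}(RMRM').
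\end{equation}
Let $K$ be eight times the quartic part of $F$, so that $K$ equals \eqref{cum}. Lemma \ref{noise} gives $\widehat K$ with $\|\widehat K-K\|_\op\lesssim\eta$. Put $M_i=\sqrt{w_i}(A_i+\mu_i\mu_i^\top)$.

Start with $V=0$ and $\mathcal W=0$. Define $V^+$ as in Lemma \ref{hits}, with $U=\operatorname{span}(\mu_i)$. Let $E_i$ be the component of $M_i^{V^+}$ orthogonal to $\mathcal W^{V^+}$. Put $\rho^2=\sum_i\|E_i\|^2$ and $\Psi_0=\sum_i[E_i]^2$.

\emph{Size of the residual.} Let $b=\max_i\|E_i\|_\op$. Evaluation at an eigenvector gives $\|\Psi_0\|_\op\ge b^2$. Testing \eqref{pair} against the largest $E_i$ gives $\|\Psi_0\|_\op\ge\rho^2/(3k)-2kb^2/3$. Hence $c\rho^2\le\|\Psi_0\|_\op\le\rho^2$.

Let $\mathcal I$ be the space of quartics $\sum_a[W_a][Q_a]$ on $V^\perp$. Split each $Q_a$ into its parts in and orthogonal to $\mathcal W$. Lemma \ref{extract} then shows that every $S\in\mathcal I$ has a representation with $\sum_a\|Q_a\|\lesssim\|S\|$. The same holds on $(V^+)^\perp$, since $\|W_a-W_a^{V^+}\|\le C\phi$.

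Let $\Psi$ and $\widehat\Psi$ be the components of $K^V$ and $\widehat K^V$ orthogonal to $\mathcal I$. The representation bound gives $\|\widehat\Psi-\Psi\|_\op\lesssim\eta$. Moreover,
\[
\Psi^{V^+}=\Psi_0+S+\tO(\eta),\qquad S=\sum_a[W_a^{V^+}][Q_a],
\]
with each $Q_a$ supported on $(V^+)^\perp$. Take inner products with $S$. Since $\Psi\perp[W_a][Q_a]$, the $a$th term on the left is at most $C\phi\|\Psi\|_\op\|Q_a\|$. By \eqref{pair}, the corresponding term for $\Psi_0$ is at most $\phi\rho^2\|Q_a\|$. Therefore
\begin{equation}\label{resid}
\|\Psi^{V^+}-\Psi_0\|\lesssim\phi(\|\Psi\|_\op+\rho^2)+\eta,\qquad \rho^2\le C\|\Psi\|_\op+\tO(\eta).
\end{equation}

\emph{One round.} Stop if $\|\widehat\Psi\|_\op\le\ell^{C'}\eta$, with $C'$ large. Otherwise let $N$ be a unit eigenmatrix for the eigenvalue of $\widehat\Psi$ of largest modulus. Add $N$ to $\mathcal W$, and add the leading features of $N^2$ to $V$.

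If $\|N-N^{V^+}\|\ge0.1$, then $u^\top N^2u\ge c$ for some unit $u\in V^+\ominus V$, and the round is a hit. Otherwise \eqref{resid} gives
\[
|\langle\Psi_0,[N]^2\rangle|\ge\tfrac12\|\Psi\|_\op\ge\max(c\rho^2,\eta).
\]
In particular $\rho^2\ge\eta$. By \eqref{pair}, some $i$ has $|\langle E_i,N\rangle|\ge c\rho$ or $\|E_iN\|\ge c\rho$. In the first case, adding $N$ reduces $\rho$ by a constant factor. In the second case, the projection $\Pi$ on the leading features satisfies $\|E_i\Pi\|\ge(c-\sqrt{c_0})\rho$. Enlarging $V$ then reduces $\rho$ by a constant factor.

\emph{Restoring flatness.} On the enlarged matrix space, of dimension $q$, diagonalize the quadratic form $G(M)=\|M^V\|^2$. Normalize the compressions of its eigenvectors with eigenvalue at least $\eta^4$, and call them $W_a$. They are orthonormal. If some $\|W_a\|_\op>\phi$, add the top eigenvector of $W_a^2$ to $V$ and recompute $G$ on the same matrix space.

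Each such addition multiplies $\det(G+\eta^4I)$ by at most $1-\phi^2/2$. This determinant lies in $[\eta^{4q},2^q]$, so there are $O(q\ell\phi^{-2})$ additions. The approximants to the $M_i$ have norm $\tO(1)$, so discarding the small eigenvalues increases $\rho$ by at most $\eta$.

\emph{Termination.} While $U_*$ is unchanged, a hit increases $\rho$ by at most $\eta$. Every other round has $\rho\ge\sqrt\eta$ and reduces $\rho$ geometrically. By Lemma \ref{hits}, the procedure stops after $O(\ell)$ rounds, and then $\rho^2\lesssim\eta$ by \eqref{resid}. Take $R_i=E_i/\sqrt{w_i}$. A matrix on $V^\perp$ whose compression to $(V^+)^\perp$ vanishes has rank at most $2k$, and the term $\mu_i\mu_i^\top$ adds at most one.
\end{proof}

\begin{lemma}\label{fiber}
For each $z\in V$, the restriction of $F$ to $\R z+V^\perp$ can be estimated within $\tO(\eta)$.
\end{lemma}
\begin{proof}
Work inside this subspace. The decomposition in Lemma \ref{diff} persists, with the rank of $L_i$ increased by at most two. Let $U$ be the span of the means and the ranges of these matrices. Its dimension is bounded. We grow $Z$ from $0$ for $O(\ell)$ rounds, adding $O(1)$ vectors each time, and use the notation of Lemma \ref{hits}.

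Write $P^{(s)}$ for the part of $P$ of degree $s$ in the variables of $Z^\perp$. Let $\mathcal G$ be the span of the products $[W]^\alpha P$ of total degree at most $J$ in which $P$ has degree at most two in $Z^\perp$. Then $\dim\mathcal G\lesssim d^2$.

\emph{A normal form.} Flatness gives $\|W_a-W_a^{Z^+}\|\lesssim\phi$. Hence the Gram matrix $\Omega$ of the $W_a^{Z^+}$ is close to $I$. Call $P$ \emph{reduced} if every $\partial_a^+=\frac12[W_a^{Z^+}](\partial)$ annihilates it. Reduced coefficients satisfy the hypothesis of Lemma \ref{extract}.

If $P$ has degree at most two in $Z^\perp$, then $\partial_b^+P$ depends only on $Z$, and $P-\sum_{a,b}\Omega^{-1}_{ab}[W_a]\partial_b^+P$ is reduced. So every element of $\mathcal G$ has reduced coefficients of degree at most two in $Z^\perp$.

Redefine $D_i=\sum_ac_{ia}W_a$ by $(A_i-D_i)^{Z^+}\perp\mathcal W^{Z^+}$. Redefine $L_i=\Pi_{Z^+}(A_i-D_i)\Pi_{Z^+}$ and $R_i=A_i-D_i-L_i$. These are bounded linear functions of $A_i$. The last one vanishes on $\mathcal W$ and on matrices supported on $Z^+$. By Lemma \ref{hits}, we still have $\sum_iw_i\|R_i\|^2\lesssim\eta$. Also $\bar\mu_i=\Pi_{Z^+}\mu_i=\mu_i+\tO(\eta)$. By linearity, \eqref{center} holds with $(\bar\mu_i,L_i)$ in place of $(\mu_i,A_i)$.

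It follows that $F=\sum_\alpha[W]^\alpha P_\alpha+\tO(\eta)$, where $P_\alpha$ is the truncation at degree $J-2|\alpha|$ of
\[
\sum_iw_i\frac{(c_i/2)^\alpha}{\alpha!}\,e^{\bar\mu_i+[L_i]/2}\big(1+\tfrac12[R_i]\big).
\]
Every $P_\alpha^{(s)}$ is reduced and has degree at most two in $(Z^+)^\perp$.

\emph{Low degrees control high degrees.} Put $x=\max_{\alpha,\,3\le s\le2m}\|P_\alpha^{(s)}\|$. We claim that
\begin{equation}\label{high}
\|P_\alpha^{(s)}\|\lesssim x+\eta\qquad\text{for all }\alpha\text{ and }s\ge3.
\end{equation}
On $Z^+$, the polynomial $P_0$ is the truncation of $\sum_iw_ie^{\bar\mu_i+[L_i]/2}$. Fix a unit $u\in Z^+\ominus Z$, and put $e_i=|\langle\bar\mu_i,u\rangle|+|u^\top L_iu|^{1/2}$. Along $u$, the coefficients of orders one and two are $\tO(\eta)$, and those of orders $3,\dots,2m$ are $O(x)$. Lemma \ref{oned}, after rescaling, gives $\sum_iw_ie_i^{2m}\lesssim x+\eta$. For zero means this holds with $m=2$, because the fourth coefficient equals $\sum_iw_ie_i^4/8$.

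Next fix a unit $v\in Z$, and put $b_i=v^\top L_iu$. The coefficient of $a^{2m}t^{2m}$ in $P_0(av+tu)$ is $O(x)$ and equals
\[
\sum_iw_i\Big(\frac{b_i^{2m}}{(2m)!}+\sum_{j<2m}\tO(|b_i|^je_i^{2m-j})\Big).
\]
Young's inequality gives $\sum_iw_ib_i^{2m}\lesssim x+\eta$. Choose $u$ and $v$ separately for each $i$. Since $\dim(Z^+\ominus Z)=O(1)$, we obtain
\[
\sum_iw_ir_i^{2m}\lesssim x+\eta,\qquad r_i=|\Pi_{Z^\perp}\bar\mu_i|+\|L_i^Z\|^{1/2}+\|\Pi_ZL_i\Pi_{Z^\perp}\|.
\]
For $s>2m$, each term of $P_\alpha^{(s)}$ is $\tO(w_ir_i^{2m})$ or $\tO(w_ir_i^m\|R_i\|)$. This proves \eqref{high}.

\emph{Finding a feature.} Let $S=\sum_\alpha\sum_{s\ge3}[W]^\alpha P_\alpha^{(s)}$. Then $\|S\|\lesssim x+\eta$, and $(I-\Pi_{\mathcal G})F=S-\Pi_{\mathcal G}S+\tO(\eta)$. The reduced coefficients of $\Pi_{\mathcal G}S$ have no part with $s\ge3$. Lemma \ref{extract} therefore gives
\[
\big(\mathcal E_\alpha(I-\Pi_{\mathcal G})F\big)^{(s)}=P_\alpha^{(s)}+\tO(\phi x+\eta),\qquad3\le s\le2m.
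\]
Expand in the monomials of $Z$. Each coefficient of $P_\alpha^{(s)}$ is a symmetric tensor $Y$ of order $s$ on $Z^\perp$. Using $\widehat F$ on the left gives an estimate $\widehat Y$. Unfold both into matrices with $\lfloor s/2\rfloor$ and $\lceil s/2\rceil\le m$ indices. By Lemma \ref{noise}, $\|\widehat Y-Y\|_\op\lesssim\phi x+\eta$.

In an adapted basis, a nonzero entry of $Y$ has at most two indices outside $Z^+\ominus Z$. By symmetry, and since $\lceil s/2\rceil\ge2$, a fixed share of $\|Y\|^2$ lies in the $O(1)$ rows indexed by $Z^+\ominus Z$. Thus $\|Y\|_\op\ge c\|Y\|$. Let $\sigma$ be the largest $\|\widehat Y\|_\op$. For $C_1$ large, these bounds give
\[
x\lesssim\sigma+\eta,\qquad\|\widehat Y-Y\|_\op\le\sigma/8+\ell^{C'}\eta.
\]
If $\sigma\le8\ell^{C'}\eta$, then $F$ is within $\tO(\eta)$ of $\mathcal G$. Return $\Pi_{\mathcal G}\widehat F$, which is accurate by Lemma \ref{noise} with $b=1$.

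Otherwise let $T$ be the tensor product of the top singular vectors of a maximizing $\widehat Y$. Then $\langle Y,T\rangle\ge c\|Y\|>0$. Since $s\ge3$, the tensor $Y$ vanishes when all its indices lie in $(Z^+)^\perp$. So a fixed share of $\|T\|^2$ has some index in $Z^+\ominus Z$. Let $T_j$ be the unfolding of $T$ along index $j$, and put $B=\sum_jT_jT_j^\top$. Then $\operatorname{tr}B=s$, and $u^\top Bu\ge c$ for a unit $u\in Z^+\ominus Z$. Adding the leading features of $B$ to $Z$ is a hit. By Lemma \ref{hits}, there are $O(\ell)$ rounds.
\end{proof}

Finally, apply Lemma \ref{fiber} to every $z\in V$ with nonnegative integer coordinates of sum at most $J$, in an orthonormal basis. Newton's formula
\[
F(z+y)=\sum_{|\beta|\le J}\binom z\beta\,\Delta_z^\beta F(z+y)\big|_{z=0},\qquad y\in V^\perp,
\]
recovers $F$ with a loss polynomial in $\dim V\le\ell^C$. We have used $\ell^C$ batches, so a union bound proves Theorem \ref{t1}.\qed

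\section{Proof of Theorem \ref{t2}}
Set $\ell=C_*w^{-1}\log(d/\eps)$. The constant $C_*$ is chosen last, so that $\ell$ exceeds any required constant multiple of $\log n$. In the zero-mean case, all centers below are set to zero, so every transformed mixture has zero means. We repeatedly use the bound $\Pr(|Y|\le t)\le Ct/\sqrt{EY^2}$, valid for any scalar Gaussian $Y$.

\subsection{From moments to parameters}
We use two published results. The first is Theorem 1.6 in the arXiv version of Bakshi et al.\ (2022). For fixed $k$, it takes $(d/\zeta)^{O(1)}$ observations from any law within total variation $\zeta$ of a $k$-component Gaussian mixture, and runs in time $(d/\zeta)^{O(1)}$. With high probability it returns at most $k$ Gaussians, and every component of weight above $C\zeta^c$ is within total variation $C\zeta^c$ of one of them.

The second is due to Arbas et al.\ (2023). The total variation distance between $N(\mu,\Sigma)$ and $N(\mu',\Sigma')$ is at least
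\[
c\min\{1,\ |\Sigma^{-1/2}(\mu'-\mu)|+\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|\}.
\]

\begin{lemma}\label{list}
Let all components be $L$-bounded, with $L\ge C\log(d/\tau)$ and $\tau$ small. From $d^m(L/\tau)^C$ observations one can list, in polynomial time, at most $2k$ pairs of a mean and a covariance. With probability $1-2e^{-L}$, the list approximates within $\tau$ the parameters of every component of weight at least $\tau$.
\end{lemma}
\begin{proof}
Put $\sigma=(\tau/L)^2$. The mixture $p_\sigma$ with components $N(\sigma\mu_i,I+\sigma^2(\Sigma_i-I))$ has transform $\F p(\sigma t)$. Estimate $\F_Jp$ within $\sigma^J$ by Theorem \ref{t1}. By (G1), the resulting Hermite polynomial approximates $p_\sigma/\gamma$ within $\zeta=C\sigma^{J/2}$ in $L^2(\gamma)$. Its norm is bounded, so clipping it to $[0,1/\zeta]$ leaves an $L^1$ error $O(\zeta)$.

Rejection sampling from $\gamma$ now supplies the synthetic observations required by Bakshi et al. For a sufficiently large constant $J$, the two cited results give the parameters of $p_\sigma$ within $C\sigma^3$. This gives those of $p$ within $\tau'=\tau/10$.

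Repeat the synthetic step $CL$ times. Keep the outputs that have a neighbor within $2\tau'$ in more than half the runs, and take a maximal subset with pairwise distances above $4\tau'$. Its neighborhoods are disjoint, so it has at most $2k$ elements. If most runs succeed, each required component is within $5\tau'$ of it.
\end{proof}

\subsection{Localization and pilot estimates}
For a center $c$ and $Q\succeq0$, let $\T$ multiply a density by $e^{-[Q](x-c)/2}$ and then push it forward by $x\mapsto(I+Q)^{1/2}(x-c)$. The multiplication is implemented by rejection sampling. It turns $\gamma_{\mu,\Sigma}$ into $\pi\gamma_{\mu_*,\Sigma_*}$, where
\[
\Sigma_*=(\Sigma^{-1}+Q)^{-1},\qquad\pi=\det(I+\Sigma Q)^{-1/2}e^{-\Delta/2}.
\]
Here $\Delta$ is the minimum of $[Q](x-c)+[\Sigma^{-1}](x-\mu)$, and $\mu_*$ is the minimizer. We call $N(\mu_*,\Sigma_*)$ the tilted Gaussian.

\begin{lemma}\label{zoom}
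Let $N(\mu,\Sigma)$ be $L$-bounded, with $L\ge2$ and $|c|\le L$. Write $\T\gamma_{\mu,\Sigma}=\pi\gamma_{\mu',\Sigma'}$. Then $\|\Sigma'-I\|\le L$ and $|\mu'|^2\le CL^2(1+\Delta)$. For every function $\chi$,
\[
\|\F_J\T(\chi\gamma_{\mu,\Sigma})\|\le L^C\pi^{1/4}\|\chi\|_{L^2(\gamma_{\mu,\Sigma})}.
\]
\end{lemma}
\begin{proof}
We have $\Sigma'^{-1}-I=(I+Q)^{-1/2}(\Sigma^{-1}-I)(I+Q)^{-1/2}$. By Ostrowski's theorem, congruence by an invertible contraction moves each ordered eigenvalue towards zero without changing its sign. This proves the first bound. The second follows from $|\mu'|^2=|\mu_*-c|^2+[Q](\mu_*-c)$ and the definition of $\Delta$. By Cauchy--Schwarz and (G2), the last norm is at most $L^C(1+\Delta)^C\pi^{1/2}\|\chi\|_{L^2}$. Now use $\pi\le e^{-\Delta/2}$.
\end{proof}

With probability $1-n^{-2}$, the components with $\pi<n^{-3}$ contribute no accepted observation. The others have $\Delta\le6\log n$. If $L\le\ell^C$, they are therefore $\ell^{C'}$-bounded after localization, so Theorem \ref{t1} and Lemma \ref{list} apply.

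\begin{lemma}\label{pilot}
Let $1/n\le\tau\le1/\ell$. There is a procedure with $n^{O(1)}$ branches that uses $d^m(\ell/\tau)^{C_0}$ observations. With probability $0.99$, one branch produces the following.
\begin{itemize}
\item[(a)] A partition of the components into groups, and a rule that assigns an observation to its group with error probability $O(n^{-2})$.
\item[(b)] For each group, coordinates in which its components are $\Lambda$-bounded, where $\ell\le\Lambda\le\ell^{C_0}$.
\item[(c)] Pilots $N(c_i,G_i)$ with $|G_i^{-1/2}(\mu_i-c_i)|+\|G_i^{-1/2}\Sigma_iG_i^{-1/2}-I\|\le\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
We follow the branch on which all choices are correct. Whenever a split is found, we restart within each part. There are fewer than $k$ splits. With probability $1-O(1/n)$ no observation is misassigned, so the parts can be coupled with exact samples from submixtures.

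\emph{Splitting by covariance.} Whiten with $d^2\ell^C$ observations, so that $\|EXX^\top-I\|\le1$ and $\mathrm{Cov}(X)\succeq I/2$. Then $B_i=\Sigma_i+\mu_i\mu_i^\top\preceq2I/w$. Within component $i$, write $XX^\top=B_i+\Xi$. For $\|M\|=1$, the variable $\langle\Xi,M\rangle$ is subexponential with scale $C/w$. Also $\|\Xi\|^2\lesssim d^2$ outside an event of negligible probability. By the matrix Chernoff bound, the empirical second moment operator of $\Xi$ has norm $\tO(1)$.

Let $M$ be the top eigenmatrix of the empirical second moment of $XX^\top-I$. The triangle inequality gives
\[
\max_i|\langle B_i-I,M\rangle|\ge\sqrt{w/2}\,\max_i\|B_i-I\|-\tO(1).
\]
The weighted average of the numbers $\langle B_i-I,M\rangle$ has modulus at most one. So either (b) holds, or two consecutive numbers differ by at least $\ell^3$. In the latter case, one of $O(d\ell)$ integer thresholds on $\langle XX^\top-I,M\rangle$ is a split.

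\emph{Localizing one component.} Suppose (b) holds, and fix a component $N(\mu,\Sigma)$. With $S=\Sigma+sI$, we maintain a pair $(c,G)$ such that
\[
S/2\preceq G\preceq2S,\qquad[S^{-1}](c-\mu)\le1.
\]
Initially $s=4\Lambda^2$, $c=0$ and $G=sI$. Put $\theta=1/(100\Lambda^2)$ and $Q=(\theta G^{-1}-I)_+$, the positive part. Then $Q\preceq2\theta S^{-1}$ and $(I+Q)^{-1}\preceq2S/\theta$. On unit vectors in the range of $Q$, the form $[\Sigma]$ is at most $1/2$. Hence $\operatorname{rank}Q\le4\Lambda^2$, and
\[
\pi\ge\tfrac12,\qquad\frac{\Sigma}{1+2\theta}\preceq\Sigma_*\preceq\Sigma,\qquad[\Sigma^{-1}](\mu_*-\mu)\le\Delta\le2\theta.
\]
Apply Lemma \ref{list} to the localized data, with accuracy a small multiple of $\theta\tau$. Branch over its list and map back, obtaining $(\hat\mu_*,\widehat\Sigma_*)$. By the displayed bounds, $(\hat\mu_*,\widehat\Sigma_*+sI/2)$ satisfies the invariant with $s/2$ in place of $s$. After $O(\log n)$ rounds, $s\le n^{-10k}$.

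\emph{A very thin component.} Suppose $\lambda_{\min}(\Sigma)<s$, and let $v$ be the bottom eigenvector of $G$. The second moment of $\langle v,X-c\rangle$ is at most $16s$ for this component, and at least $1/2$ for another. For some $0\le j<k$, no component has its second moment in $(16sn^{9j},16sn^{9j+9}]$. Thresholding $\langle v,X-c\rangle^2$ at $16sn^{9j+2}$ is then a split with error $O(n^{-2})$.

\emph{The pilot.} Otherwise $S\preceq2\Sigma$. One more round estimates $(\mu_*,\Sigma_*)$ within a small multiple of $\tau$ in coordinates where $\Sigma=I$. Substitute the estimates in
\[
\Sigma^{-1}=\Sigma_*^{-1}-Q,\qquad\mu=\mu_*+\Sigma Q(\mu_*-c).
\]
In those coordinates $\|Q\|_\op\le2\theta$ and $|\mu_*-c|\le2$. The error grows by a bounded factor, which proves (c).
\end{proof}

\subsection{Localized moments determine the density}
Fix an integer $K$, and put $J=2^k(K+1)$.

\begin{lemma}\label{rep}
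Let $g=\sum_{i\le k}P_i\gamma_{\mu_i,S_i}$ with $\deg P_i\le K$. Suppose the Gaussians are $L$-bounded and $S_i\succeq I/L$. Then $g$ is an integral, over a measure of bounded mass, of functions $\psi\gamma_{\mu,S}$. Here $\mu\in\operatorname{conv}(\mu_i)$, $S\in\operatorname{conv}(S_i)$, $\deg\psi\le J$, and $\|\psi\|_{L^2(\gamma_{\mu,S})}\le L^C\|\F_Jg\|$.
\end{lemma}
\begin{proof}
Fix $t$, and put $\theta_i(s)=s\mu_i(t)+s^2[S_i-I](t)/2$. The function $f_0(s)=\F g(st)$ is a sum of polynomial multiples of the $e^{\theta_i(s)}$. The operator $\partial_s-\theta_i'$ lowers the degree of the $i$th polynomial and raises the others by at most one. Apply it $2^{i-1}(K+1)$ times, for $i=1,\dots,k$ in turn. This defines $f_{j+1}=f_j'-\theta_{i_j}'f_j$, with $f_N=0$ for some $N\le J$.

Repeated variation of constants gives
\[
\F g(t)=\sum_{j<N}f_j(0)\int_{1=s_0>\dots>s_{j+1}=0}\exp\Big\{\sum_{l\le j}\big(\theta_{i_l}(s_l)-\theta_{i_l}(s_{l+1})\big)\Big\}\,ds_1\cdots ds_j.
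\]
The exponential is $\F\gamma_{\mu,S}(t)$, where $\mu=\sum_l(s_l-s_{l+1})\mu_{i_l}$ and $S=\sum_l(s_l^2-s_{l+1}^2)S_{i_l}$. As a function of $t$, the factor $f_j(0)$ is a form $q_j$ of degree $j$, with $\|q_j\|\le L^C\|\F_Jg\|$. Multiplication by $q_j$ corresponds to applying $q_j(-\partial)$ to $\gamma_{\mu,S}$. Hermite orthogonality and $S\succeq I/L$ give the bound on $\psi$.
\end{proof}

Now fix one group. Its pilots are $2\Lambda$-bounded. Let $\mathcal V$ be the space of sums $\sum_iP_i\gamma_{c_i,G_i}$ with $\deg P_i\le K$. Let $\kappa_{ij}$ be the least number such that
\[
G_i+(c_i-c_j)(c_i-c_j)^\top\preceq\kappa_{ij}G_j.
\]
For a large constant $B$, choose $L=(16\Lambda^2)^{B^r}$ with $0\le r\le k^2$ so that no $\kappa_{ij}$ lies in $(L,L^B]$. If $\kappa_{ij},\kappa_{jl}\le L$, then $\kappa_{il}\le L^3$, and hence $\kappa_{il}\le L$. Thus $\kappa_{ij}\le L$ defines a preorder. Choose a representative $a$ of each equivalence class. Let $\T_a$ use the center $c_a$ and $Q_a=(L^{-3}G_a^{-1}-I)_+$. As before, $\operatorname{rank}Q_a\le L$ and $(I+Q_a)^{-1}\preceq L^3G_a$.

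\begin{lemma}\label{obs}
For $B$ large enough, every $g\in\mathcal V$ satisfies $\|g\|_{L^1}\le L^C\max_a\|\F_J\T_ag\|$.
\end{lemma}
\begin{proof}
The exponents $C$ in this proof do not depend on $B$. Write $g=\sum_ag_a$ by classes, and put $x_a=\|\F_J\T_ag_a\|$. Apply Lemma \ref{rep} to $\T_ag_a$, with $L^C$ in place of $L$, and map back. The Gaussians that occur have parameters in the convex hulls of those of the tilted pilots of class $a$. They satisfy
\begin{equation}\label{near}
G_a/(2L)\preceq\Sigma\preceq LG_a,\qquad[G_a^{-1}](\mu-c_a)\le4L.
\end{equation}
They are also $L^C$-bounded, because tilting changes a pilot covariance by a matrix whose rank and operator norm are at most $L$. Under each of them, $Ee^{2[Q_a](X-c_a)}\le C$. Undo the tilt, and apply H\"older's inequality and hypercontractivity. This represents $g_a$ as an integral of functions $\chi\gamma_{\mu,\Sigma}$ with $\|\chi\|_{L^2}\le L^Cx_a$. By Lemma \ref{zoom},
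\[
\|g_a\|_{L^1}\le L^Cx_a,\qquad\|\F_J\T_bg_a\|\le L^Cx_a\sup\pi^{1/4},
\]
where $\pi$ ranges over the acceptance probabilities of these Gaussians under $\T_b$.

Suppose $\kappa_{ab}>L^B$. By \eqref{near}, there is a vector $v$ with $v^\top G_bv=1$ and $E\langle v,X-c_b\rangle^2\ge L^{B-C}$. Under the Gaussian tilted by $Q_b$, Lemma \ref{zoom} bounds this second moment by $L^C(1+\Delta)$. If $\Delta\le L^{B/2}$, then
\[
\pi/2\le\Pr\big(|\langle v,X-c_b\rangle|\le L^{C+B/4}\big)\le L^{C'-B/4}.
\]
For larger $\Delta$, the same bound follows from $\pi\le e^{-\Delta/2}$.

Put $x=\max_ax_a$. We have shown that
\[
x_b\le\|\F_J\T_bg\|+L^C\sum_{a\ne b,\ \kappa_{ab}\le L}x_a+L^{C-B/16}x.
\]
Induction along the partial order of the classes gives
\[
x\le L^{C'}\big(\max_b\|\F_J\T_bg\|+L^{-B/16}x\big).
\]
Taking $B>16(C'+1)$ absorbs the last term.
\end{proof}

\subsection{Completion of the proof}
Take $K\ge C_0$ and $\eta=\eps\ell^{-C_2}$, with $C_2$ large. Apply Lemma \ref{pilot} with $\tau=\eta^{2/K}$. It uses $\tO(d^m\eta^{-2})$ observations. Let $p'$ be the normalized mixture of one group. By (G1),
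\[
\gamma_{\mu_i,\Sigma_i}=(P_i+r_i)\gamma_{c_i,G_i},\qquad\deg P_i\le K,\quad\|P_i-1\|_{L^2}\le C\sqrt\tau,\quad\|r_i\|_{L^2}\le C\eta.
\]
Hence there is $g^*\in\mathcal V$ with $\|g^*-p'\|_{L^1}\le C\eta$. By Lemma \ref{zoom}, it also satisfies $\|\F_J\T_a(g^*-p')\|\lesssim\eta$ for every $a$.

Each $\T_a$ accepts component $a$ with probability at least $1/2$. Theorem \ref{t1} and the observed acceptance frequency estimate $\F_J\T_ap'$ within $\tO(\eta)$. The components with $\pi<n^{-3}$ contribute only $\tO(n^{-3/4})$ to this polynomial, by Lemma \ref{zoom}. Fit $\hat g\in\mathcal V$ to the estimates by least squares. This is a linear problem of size $d^{O(1)}$ whose coefficients are explicit Gaussian moments. Comparison with $g^*$ and Lemma \ref{obs} give $\|\hat g-p'\|_{L^1}\lesssim\eta$.

Combine the groups with their observed frequencies, and clip the sum to $[0,2\sum_i\gamma_{c_i,G_i}]$. Clipping costs $O(\eta)$, because hypercontractivity gives, under the $i$th pilot,
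\[
E(P_i+r_i-2)_+\le E|P_i-1|^K+E|r_i|\le C\eta.
\]

Discard any branch that exceeds its time bound or has an invalid pilot. There remain $n^{O(1)}$ candidates, one of which has error $\tO(\eta)$. Select $h$ by minimum distance on a fresh sample, using the test functions $\operatorname{sign}(h'-h'')$ for pairs of candidates. Its error is at most three times the best error, plus a constant times the largest error in the estimated integrals (Devroye and Lugosi, 2001).

By Hoeffding's inequality, $O(\eta^{-2}\log n)$ observations estimate all the integrals against $p$ within $\eta$. Each candidate is at most $2k$ times the uniform mixture of its pilots. Its integrals can therefore be computed by importance sampling, and the selected $h$ can be sampled by rejection. The final error is $\tO(\eta)$, which is at most $\eps$ for $C_2$ large.\qed

\section*{References}
{\small\setlength{\parskip}{0.2em}
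Acharya, J., Diakonikolas, I., Li, J. and Schmidt, L. (2017). Sample-optimal density estimation in nearly-linear time. \emph{SODA}.

Anderson, P., Bafna, M., Buhai, R.-D., Kothari, P. and Steurer, D. (2024). Dimension reduction via sum-of-squares and improved clustering algorithms for non-spherical mixtures. arXiv:2411.12438.

Arbas, J., Ashtiani, H. and Liaw, C. (2023). Polynomial time and private learning of unbounded Gaussian mixture models. \emph{ICML}.

Ashtiani, H., Ben-David, S., Harvey, N., Liaw, C., Mehrabian, A. and Plan, Y. (2020). Near-optimal sample complexity bounds for robust learning of Gaussian mixtures via compression schemes. \emph{J. ACM}.

Bakshi, A., Diakonikolas, I., Jia, H., Kane, D., Kothari, P. and Vempala, S. (2022). Robustly learning mixtures of $k$ arbitrary Gaussians. \emph{STOC}; arXiv:2012.02119.

Belkin, M. and Sinha, K. (2010). Polynomial learning of distribution families. \emph{FOCS}.

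Compton, S. and Li, J. (2026). Density estimation for Hellinger via minimum-distance estimators: mixtures of Gaussians, log-concave, and more. arXiv:2606.11469.

Cook, R. D. and Weisberg, S. (1991). Discussion of ``Sliced inverse regression for dimension reduction''. \emph{JASA}.

Damian, A., Lee, J. D. and Bruna, J. (2025). The generative leap. arXiv:2506.05500.

De, A. and Servedio, R. (2014). Efficient deterministic approximate counting for low-degree polynomial threshold functions. \emph{STOC}.

Devroye, L. and Lugosi, G. (2001). \emph{Combinatorial Methods in Density Estimation}. Springer.

Devroye, L., Mehrabian, A. and Reddad, T. (2020). The minimax learning rates of normal and Ising undirected graphical models. \emph{Electron. J. Stat.}

Diakonikolas, I., Kane, D. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.

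Diakonikolas, I., Kane, D. and Stewart, A. (2018). Learning geometric concepts with nasty noise. \emph{STOC}.

Hardt, M. and Price, E. (2015). Tight bounds for learning a mixture of two Gaussians. \emph{STOC}.

He, H. and Cheng, G. (2026). Sharp proper estimation of fixed-component Gaussian location mixtures in polynomial time. arXiv:2608.12701.

Ho, N. and Nguyen, X. (2016). Convergence rates of parameter estimation for some weakly identifiable finite mixtures. \emph{Ann. Statist.}

Jiao, S., Frostig, R. D. and Ombao, H. (2020). Variation pattern classification of functional data. arXiv:2004.00855.

Kalai, A., Moitra, A. and Valiant, G. (2010). Efficiently learning mixtures of two Gaussians. \emph{STOC}.

Kamath, G., Li, J., Singhal, V. and Ullman, J. (2019). Privately learning high-dimensional distributions. \emph{COLT}.

Karlin, S. (1968). \emph{Total Positivity}. Stanford University Press.

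Liu, A. and Moitra, A. (2022). Learning GMMs with nearly optimal robustness guarantees. \emph{COLT}.

Moitra, A. and Valiant, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. \emph{FOCS}.

Tropp, J. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}

Vempala, S. and Wang, G. (2004). A spectral algorithm for learning mixture models. \emph{J. Comput. Syst. Sci.}\par}
\end{document}
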